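\documentclass[preprint,11pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\parskip=\smallskipamount

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\di}{\partial}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\begin{frontmatter}
\title{Log Calabi--Yau Manifolds and the Oka Property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the complement of a simple normal crossing anticanonical
divisor in a rationally connected projective manifold is Oka, and that
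every affine algebraic manifold of logarithmic Kodaira dimension zero is
Oka. The proof also shows that an affine manifold is measure hyperbolic
if and only if it is of logarithmic general type.
\smallskip

\noindent
{\bf R\'esum\'e}
\smallskip

{\bf Vari\'et\'es log Calabi--Yau et propri\'et\'e d'Oka.}
Le compl\'ementaire d'un diviseur anticanonique \`a croisements normaux
simples dans une vari\'et\'e projective lisse rationnellement connexe est
une vari\'et\'e d'Oka. Il en va de m\^eme de toute vari\'et\'e affine lisse
de dimension de Kodaira logarithmique nulle. Une vari\'et\'e affine lisse
est hyperbolique au sens de la mesure si et seulement si elle est de type
log-g\'en\'eral.
\end{abstract}
\end{frontmatter}

\section{Oka properties of Calabi--Yau pairs}
\label{sec:intro}

A complex manifold $Y$ is {\em Oka} if each holomorphic map to $Y$ from a
neighborhood of a compact convex set in $\C^m$ is a uniform limit, on that
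set, of entire maps $\C^m\to Y$. This implies the parametric Oka principle
for maps from reduced Stein spaces to $Y$ \cite{F:manifolds}, and for
liftings in stratified fiber bundles with such fibers \cite{F:maps}.
Algebraic manifolds of logarithmic general type are never Oka
\cite{CG,Sakai}, whereas rationally connected projective manifolds always
are \cite{ADGWX}. This paper concerns the borderline case, in which the
logarithmic canonical bundle is trivial.

Our varieties are complex, irreducible and quasi-projective. A
{\em Calabi--Yau pair} $(X,\Delta)$ consists of a normal projective variety
$X$ and an effective $\Q$-divisor $\Delta$ such that $(X,\Delta)$ is log
canonical and $K_X+\Delta\sim_\Q 0$. We write $\lfloor\Delta\rfloor$ for the
union of the components of $\Delta$ with coefficient one. A morphism
$f\colon\PP^1\to W$ to a smooth variety is {\em very free} if $f^*TW$ is
ample. A projective manifold contains a very free curve exactly when it is
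rationally connected \cite[IV.3.7]{Kollar}.

\begin{theorem}
\label{th:main}
Let $(X,\Delta)$ be a Calabi--Yau pair such that the smooth locus of $X$
contains a very free rational curve. Then
$X\setminus(\lfloor\Delta\rfloor\cup\Sigma)$ is an Oka manifold for every
closed algebraic subset $\Sigma\supset X_{\rm sing}$ of codimension at
least two.

In particular, the complement of a simple normal crossing anticanonical
divisor in a rationally connected projective manifold is Oka.
\end{theorem}

Recall that the {\em logarithmic Kodaira dimension} $\bar\kappa(Y)$ of a
smooth variety $Y$ is the Iitaka dimension of $K_X+D$, where $X$ is a smooth
compactification whose boundary $D=X\setminus Y$ has simple normal
crossings. One says that $Y$ is of {\em logarithmic general type} if
$\bar\kappa(Y)=\dim Y$. For affine manifolds no assumption on rational
curves is needed.

\begin{theorem}
\label{th:affine}
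Every smooth affine variety of logarithmic Kodaira dimension zero is an
Oka manifold.
\end{theorem}

The Oka property of divisor complements is an old problem (see
\cite{F:recent}). Buzzard and Lu \cite{BL} showed that the complement of a
smooth plane cubic is dominable by $\C^2$. Kusakabe \cite{Kusakabe} and Xie
\cite{Xie} proved that complements of smooth quadrics and cubics are Oka.
The closest earlier work is that of An, Du, Guo, Wang and Xie \cite{ADGWX};
see also \cite{ADGWX2}. They proved that $X\setminus D$ is Oka if there is
a rational curve which meets $D$ at most once and on which $TX(-\log D)$ is
ample. No such curve exists when $K_X+D$ is trivial. In that situation they
settled the case of a smooth hypersurface of degree $n+1$ in $\PP^n$, by an
explicit study of lines. Theorem \ref{th:main} gives the following.

\begin{corollary}
\label{cor:complements}
Let $D$ be a reduced divisor in a projective manifold $X$ such that $(X,D)$
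is log canonical.

\noindent{\rm (i)} If $X$ is rationally connected and $-(K_X+D)$ is
semiample, then $X\setminus D$ is Oka.

\noindent{\rm (ii)} If $X$ is Fano of Picard number one, then $X\setminus D$
is Oka if and only if $K_X+D$ is not ample. For $X=\PP^n$ this means that
$\deg D\le n+1$.

\noindent{\rm (iii)} If $X\subset\PP^N$ is a complete intersection of
positive dimension and of degrees $d_1,\ldots,d_c$, and $D$ is a hyperplane
section, then $X\setminus D\subset\C^N$ is Oka if and only if
$d_1+\cdots+d_c\le N$.
\end{corollary}

By \cite[Corollaries 1.2 and 1.4]{F:maps}, stratified holomorphic fiber
bundles whose fibers are among these Oka manifolds have the parametric Oka
property, and ordinary holomorphic bundles with such fibers are Oka maps.
The following case of \cite[Question 1.3]{F:maps} is not decided here.

\begin{question}
Consider a proper holomorphic family of rationally connected manifolds with
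an anticanonical divisor having relative simple normal crossings. Is the
projection from the complement of this divisor an Oka map?
\end{question}

Nor does our method apply to compact Calabi--Yau manifolds, since it needs
$\Delta\ne0$. For K3 surfaces and some other compact examples, see
\cite{OpenAI,XZ}.

An $n$-dimensional complex manifold is {\em measure hyperbolic} if its
Kobayashi--Eisenman measure, defined by holomorphic maps from the
$n$-dimensional polydisc, is positive on every nonempty open set
\cite[Chapter 7]{Kobayashi}. Manifolds of logarithmic general type have this
property \cite{CG,Sakai}. Kobayashi asked about the converse for compact
manifolds. We prove it for affine ones.

\begin{theorem}
\label{th:measure}
For a smooth affine variety $Y$ of positive dimension the following are
equivalent:
\begin{itemize}
\item[\rm (a)] $Y$ is not of logarithmic general type;
\item[\rm (b)] there are a variety $T$ and a dominant morphism
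$T\times\C^*\to Y$ which is nonconstant on the general $\{t\}\times\C^*$;
\item[\rm (c)] $Y$ is not measure hyperbolic.
\end{itemize}
\end{theorem}

In particular, an affine manifold without entire curves is of logarithmic
general type. When $K_X+D$ has negative degree on moving curves, the
logarithmic bend-and-break of Chen and Tseng \cite{CT} provides rational
curves with at most one boundary point. The new case in Theorem
\ref{th:measure} is that of degree zero.

Besides standard results we use two recent theorems. The first is the local
criterion of \cite{ADGWX}, stated as Theorem \ref{th:LAP}; it is not needed
for Theorem \ref{th:measure}. The second is Xu's theorem \cite{Xu} on
singular Fano varieties, stated as Theorem \ref{th:Xu}; it is not needed for
Theorem \ref{th:main} or Corollary \ref{cor:complements}.

\section{Reduction of Theorem \ref{th:main} to a local approximation property}
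\label{sec:reduction}

Set $\D_r=\{w\in\C\colon |w|<r\}$. Following \cite{ADGWX}, an
$n$-dimensional complex manifold $Y$ has the {\em Local Approximation
Property} (LAP) at $y_0\in Y$ if there are a neighborhood $V$ of $y_0$, a
number $\epsilon>0$, radii $\rho_\nu\to\infty$, and holomorphic maps
\[
   h_{j,\nu}\colon V\times\D_{\rho_\nu}\to Y,\qquad h_{j,\nu}(y,0)=y
   \qquad (j=1,\ldots,n),
\]
which converge locally uniformly on $V\times\D_\epsilon$, as $\nu\to\infty$,
to maps $h_j$ whose velocities $\di_wh_j(y_0,0)$ form a basis of $T_{y_0}Y$.
The next result is proved in \cite{ADGWX} by a development of the method of
\cite{OpenAI}.

\begin{theorem}[An, Du, Guo, Wang and Xie]
\label{th:LAP}
A connected complex manifold which has {\rm LAP} at all points outside a
proper closed complex subvariety is Oka.
\end{theorem}

If $Y'$ has LAP at $y'$ and $\pi\colon Y'\to Y$ is a submersion at $y'$,
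then $Y$ has LAP at $\pi(y')$. Indeed, one composes the maps $h_{j,\nu}$
with $\pi$ and with a local section through $y'$. Hence having LAP on a
nonempty Zariski open set passes from the source to the target of a dominant
morphism of smooth varieties.

A regular differential form on a smooth variety is {\em logarithmic} if it
has logarithmic poles along the boundary of one, and hence every, smooth
compactification with simple normal crossing boundary. We use the following
standard facts (see \cite{Deligne} and \cite[Chapter 11]{Iitaka}).
\begin{itemize}
\item[(L1)] Wedge products of logarithmic forms, and their pullbacks by
arbitrary morphisms of smooth varieties, are logarithmic.
\item[(L2)] Let $\eta$ be logarithmic on a dense open subset of a smooth
variety $M'$. Near a general point of a prime divisor $\{t=0\}$ in $M'$ we
have $\eta=\alpha+t^{-1}dt\wedge\beta$ with $\alpha,\beta$ holomorphic.
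If $D\subset M'$ is a smooth divisor and $\eta$ is logarithmic on
$M'\setminus D$, then its residue is logarithmic on $D$.
\item[(L3)] Call a rational $m$-canonical form {\em logarithmic} if its
order along every prime divisor on every smooth birational model is at least
$-m$. For regular forms of top degree this agrees with the definition above.
The property holds for a form if and only if it holds for its pullback by a
dominant generically finite map, since $\ord+m$ is multiplied by the
ramification index.
\end{itemize}

The main work lies in the next statement.

\begin{proposition}
\label{prop:key}
Let $W$ be a smooth variety of dimension $n\ge1$ containing a very free
rational curve, let $D\subset W$ be a reduced divisor, and set
$U=W\setminus D$. Assume that $W$ carries a logarithmic rational $n$-form
$\Omega$ with $\Div\Omega=-D$. Then at every point $y_0$ of a nonempty
Zariski open subset of $U$ the following hold:
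\begin{itemize}
\item[\rm (i)] $U$ has {\rm LAP} at $y_0$;
\item[\rm (ii)] the limit maps $h_j$ can be chosen so that
$\varphi(h_j(y_0,w))$ is a Laurent polynomial in $e^w$ for every regular
function $\varphi$ on $U$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:main}]
Set $W_0=X\setminus\Sigma$, $D_0=\lfloor\Delta\rfloor\cap W_0$ and
$Y=W_0\setminus D_0$. A general deformation of a very free curve misses a
given subset of codimension two \cite[II.3.7]{Kollar}, so there is a very
free curve $f\colon\PP^1\to W_0$. We get rid of the fractional part of
$\Delta$ by passing to a projective bundle.

Choose $m\ge2$ and a rational $m$-canonical form $\omega$ on $X$ with
$\Div\omega=-m\Delta$. It is logarithmic because $(X,\Delta)$ is log
canonical. Let $E=\cO(K_{W_0}+D_0)\oplus\cO^{m-1}$, and let
$\pi\colon W\to W_0$ be the bundle of lines in $E$. A local generator
$\theta$ of $\cO(K_{W_0}+D_0)$ gives fiber coordinates $y_1,\ldots,y_m$ on
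$E$. It also gives a regular function $g$ with $\theta^{\otimes m}=g\omega$.
Put
\[
  Q=gy_1^m+y_2^m+\cdots+y_m^m,\qquad
  \Omega=\frac{\theta}{Q}\wedge\sum_{j=1}^m(-1)^{j-1}y_j\,
  dy_1\wedge\cdots\widehat{dy_j}\cdots\wedge dy_m .
\]
Replacing $\theta$ by $c\theta$ replaces $g$ by $c^mg$ and $y_1$ by $y_1/c$.
Since $dc\wedge\theta=0$, neither $Q$ nor $\Omega$ changes. Thus $\Omega$ is
a rational form of top degree on $W$, and
\[
   \Div\Omega=-D,\qquad D=\pi^{-1}(D_0)+\{Q=0\}.
\]
The divisor $D$ is reduced, because $\{Q=0\}$ contains no fiber of $\pi$ and
meets the general fiber in a smooth Fermat hypersurface.

Let $X^\sharp$ be a model of the field obtained by adjoining $g^{1/m}$ to
$\C(X)$. The form $\theta^\sharp=\theta/g^{1/m}$ on $X^\sharp$ is an $m$-th
root of $\omega$, so it is logarithmic by (L3). Using $g^{1/m}y_1$ in place
of $y_1$ identifies the pullback of $W$ birationally with
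$X^\sharp\times\PP^{m-1}$. The form $\Omega$ becomes the product of
$\theta^\sharp$ with the form on $\PP^{m-1}$ having a simple pole along the
Fermat hypersurface of degree $m$. By (L1) and (L3), $\Omega$ is logarithmic.

For large $a$ the bundle $f^*E$ has a line subbundle $\cO(-a)$, and this
lifts $f$ to $W$. Along the lift, the vertical tangent bundle of $\pi$ is a
quotient of the ample bundle $(f^*E)(a)$. Hence the lift is very free.

Proposition \ref{prop:key} therefore applies to $U=W\setminus D$. Since
$\pi\colon U\to Y$ is surjective, we obtain:
\begin{equation}
\label{eq:generic}
  \text{$Y$ has LAP on a nonempty Zariski open subset.}
\end{equation}
By Theorem \ref{th:LAP}, $Y$ is Oka.
\end{proof}

Part (ii) of the proposition gives a supplement to this proof. Let
$\varphi\colon Y\to Z$ be a nonconstant morphism to a closed subvariety
$Z\subset\C^N$. Applying (ii) to the components of $\varphi\circ\pi$, with a
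velocity that is not annihilated by $d(\varphi\circ\pi)$, we find:
\begin{equation}
\label{eq:Cstar}
  \text{for general $y\in Y$, some nonconstant morphism $\C^*\to Z$
  passes through $\varphi(y)$.}
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:complements}]
For (i), take $\Delta=D+D'/m$, where $m\ge2$ is sufficiently divisible and
$D'\in|-m(K_X+D)|$ is general. By Bertini's theorem on a log resolution,
$(X,\Delta)$ is a Calabi--Yau pair with $\lfloor\Delta\rfloor=D$.

Fano manifolds are rationally connected, and in (iii) we have
$K_X+D=\cO_X(d_1+\cdots+d_c-N)$. So the sufficiency in (ii) and (iii)
follows from (i). In the remaining cases $K_X+D$ is ample. Since the pair is
log canonical, $X\setminus D$ is then of logarithmic general type, hence not
Oka.
\end{proof}

\section{Proof of Proposition \ref{prop:key}}
\label{sec:proof}

We consider rational curves in $W$ through a given point of $U$. We shall
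see that their intersection points with $D$ can be placed freely on $\PP^1$.
Sending all but one of these points to infinity produces the large discs
required in LAP. The form $\Omega$ ensures that the curves converge near the
given point, and that the limiting velocities span the tangent space.

The map $\Phi$ below, and the fact that it is generically \'etale, appear in
the work of Keel and Yu \cite{KY} on affine log Calabi--Yau varieties
containing a torus. Curves that meet a Calabi--Yau hypersurface in two points
were used by Voisin \cite{Voisin} in her study of pseudovolume forms.

We may delete the singular locus of $D$ from $W$, so assume that $D$ is
smooth. Let $s$ be an affine coordinate on $\PP^1$. The very free maps
$f\colon\PP^1\to W$ form a smooth space with tangent spaces
$H^0(\PP^1,f^*TW)$, and the evaluation map is a submersion
\cite[II.3]{Kollar}. Hence a general $f$ in a fixed component is transverse
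to $D$ and maps $0$ and $\infty$ into $U$. For such $f$ write
\[
   f^{-1}(D)=\{1/u_1,\ldots,1/u_k\},\qquad u_i\in\C^*,\qquad
   k=D\cdot f=-K_W\cdot f>0 .
\]
Let $M$ be a connected component of the space of these maps together with an
ordering of $f^{-1}(D)$. It is a smooth variety of dimension $n+k$. Set
\[
  F(f,s)=f(s),\quad x(f)=f(0),\quad A(f)=f'(0)\in T_{x(f)}U,\quad
  \Phi=(u,x)\colon M\to\C^k\times U .
\]
We shall use two properties of $M$.
\begin{itemize}
\item[(M1)] The group $\C^*$ acts on $M$ by $f(s)\mapsto f(\lambda s)$. This
preserves $x$ and multiplies both $u=(u_1,\ldots,u_k)$ and $A$ by $\lambda$.
\item[(M2)] The map $(x,A)\colon M\to TU$ is a submersion, because
$H^1(\PP^1,f^*TW(-2))=0$.
\end{itemize}

\begin{lemma}
\label{lem:formula}
There are logarithmic $(n-1)$-forms $\eta_1,\ldots,\eta_k$ on $M$ such that
\begin{equation}
\label{eq:formula}
   F^*\Omega=x^*\Omega+\sum_{i=1}^k
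   \frac{u_i\,ds+s\,du_i}{1-su_i}\wedge\eta_i .
\end{equation}
\end{lemma}

\begin{proof}
Let $-\eta_i$ be the pullback of the residue of $\Omega$ by the morphism
$M\to D$, $f\mapsto f(1/u_i)$. It is logarithmic by (L1) and (L2). By
transversality, $F^*\Omega$ has a logarithmic pole with residue $-\eta_i$
along each of the disjoint divisors $\{su_i=1\}$, and no other poles.

The $i$-th summand in \eqref{eq:formula} equals
$-d\log(1-su_i)\wedge\eta_i$. It has the same residue along $\{su_i=1\}$ and
one more logarithmic pole, along $\{s=\infty\}$. So the difference between
$F^*\Omega$ and the sum has at most a logarithmic pole along
$M\times\{\infty\}$. The bundle $K_{\PP^1}(\infty)$ has no nonzero sections,
so this difference is the pullback of a form on $M$. Restriction to $s=0$
shows that this form is $x^*\Omega$.
\end{proof}

Choose a nonempty affine open set $U_0\subset U$ with \'etale coordinates
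$z_1,\ldots,z_n$. We also write $z_j$ for $z_j\circ x$. Let
$\Omega=b\,dz_1\wedge\cdots\wedge dz_n$ and $A=\sum_jA_j\,\di/\di z_j$; the
function $b$ has no zeros on $U_0$. Contracting \eqref{eq:formula} with
$\di/\di s$ and restricting to $s=0$ gives the following identity on
$x^{-1}(U_0)$:
\begin{equation}
\label{eq:A}
   b\sum_{j=1}^n(-1)^{j-1}A_j\,
   dz_1\wedge\cdots\widehat{dz_j}\cdots\wedge dz_n=\sum_{i=1}^ku_i\,\eta_i .
\end{equation}

\begin{lemma}
\label{lem:integral}
After shrinking $U_0$, the functions $A_j$ are integral over the ring
$\C[U_0][u_1,\ldots,u_k]$. The map $\Phi$ is dominant and generically finite.
\end{lemma}

\begin{proof}
Embed $M$ as a dense open subset in a smooth variety $M'$ on which $\Phi$
extends to a proper morphism $M'\to\C^k\times U$. Let $\Gamma\subset M'$ be a
prime divisor dominating $U$. At a general point of $\Gamma$ the map
$x|_\Gamma$ is a submersion. Hence $z_1,\ldots,z_n$ and a local equation $t$
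of $\Gamma$ are part of a coordinate system on $M'$.

The $u_i$ are regular on $M'$. By (L2), the right hand side of \eqref{eq:A}
therefore has the form $\alpha+t^{-1}dt\wedge\beta$ with $\alpha,\beta$
holomorphic. The coefficients of its monomials that do not contain $dt$ are
holomorphic. Thus no $A_j$ has a pole along $\Gamma$.

It follows that no polar divisor of $A_j$ dominates $U$. After shrinking
$U_0$, the $A_j$ are regular on the preimage of $\C^k\times U_0$ in $M'$. As
this preimage is proper over the affine variety $\C^k\times U_0$, they are
integral over its coordinate ring.

In particular, each $A_j$ is algebraic over the field generated by the $u_i$
and $\C(U)$. So at a general point $f\in M$ every $dA_j$ vanishes on
$\ker d\Phi$. Let $\cN=f^*TW(-\log D)$. Its sections are those sections of
$f^*TW$ which are tangent to $D$ at the points $1/u_i$. Hence $\ker d\Phi$
consists of the sections of $\cN$ that vanish at $s=0$.

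If this kernel is nonzero, then $\cN$ has a line summand of positive degree.
There is then a section $\sigma=\sum_j\sigma_j\,\di/\di z_j$ of $\cN$ with a
simple zero at $s=0$. It lies in $\ker d\Phi$ and satisfies
$dA_j(\sigma)=\sigma_j'(0)\ne0$ for some $j$, a contradiction. So $d\Phi$ is
injective at $f$. Since $\dim M=n+k$, it is bijective.
\end{proof}

Choose a proper closed algebraic subset $B\subset\C^k\times U_0$ over whose
complement $\Phi$ is a finite unramified covering, say of degree $N$. Let
$M_0\subset M$ be the total space of this covering. On $M_0$ the functions
$(u,z)$ are local coordinates. Define $r_i(f)\in T_{x(f)}U$ for $f\in M_0$ by
\[
   \eta_i\equiv\iota_{r_i}\Omega \pmod{du_1,\ldots,du_k},
\]
where $\iota$ denotes contraction. Let $f(u,y)$ be a local inverse of $\Phi$.
We regard $A$ and the $r_i$ as vector fields in $y$ depending on $u$, and
set $G(u,s,y)=f(u,y)(s)$.

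\begin{lemma}
\label{lem:transport}
Wherever $su_i\ne1$ for all $i$, we have
\begin{equation}
\label{eq:transport}
   \di_sG=d_yG\,(R),\qquad R=\sum_{i=1}^k\frac{u_i\,r_i}{1-su_i}.
\end{equation}
Moreover,
\begin{equation}
\label{eq:dA}
   A=\sum_{i=1}^ku_ir_i,\qquad \frac{\di A}{\di u_i}=r_i .
\end{equation}
\end{lemma}

\begin{proof}
Restricting \eqref{eq:formula} to a slice on which $u$ and $s$ are constant,
we see that $y\mapsto G(u,s,y)$ preserves $\Omega$. In particular $d_yG$ is
invertible. Now contract \eqref{eq:formula} with $\di/\di s$, or with
$\di/\di u_i$, and then restrict to such a slice. This gives
\[
   (d_yG)^{-1}\di_sG=R,\qquad
   (d_yG)^{-1}\di_{u_i}G=\frac{s\,r_i}{1-su_i}.
\]
At $s=0$ we have $G=y$ and $\di_sG=A$. The first equation thus gives
\eqref{eq:transport} and the first identity in \eqref{eq:dA}. Differentiating
the second equation at $s=0$ gives the other one.
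\end{proof}

Let $e_1,\ldots,e_k$ be the standard basis of $\C^k$. We now let $u$ tend to
$e_i$ along a line. The vectors $v\in\C^k$ such that
$\{e_i+v\}\times U_0\not\subset B$ for all $i$ form a dense Zariski open set.
Fix a finite set $\cV$ of such vectors on which no nonzero polynomial of
degree at most $N$ vanishes identically.

\begin{lemma}
\label{lem:branches}
There is a nonempty Zariski open set $U_1\subset U_0$ with the following
property. Given $y_0\in U_1$, $i\in\{1,\ldots,k\}$ and $v\in\cV$, there are a
ball $V$ around $y_0$ and finitely many holomorphic maps
\[
   f\colon(\D_\delta\setminus\{0\})\times V\to M_0,\qquad
   \Phi(f(\tau,y))=(e_i+\tau^qv,\,y),
\]
where $\delta>0$ and the integer $q\ge1$ depend on the map, such that:
\begin{itemize}
\item[\rm (a)] for small $t\ne0$, all $N$ points of $\Phi^{-1}(e_i+tv,y_0)$
lie in the union of their images;
\item[\rm (b)] the vector fields $r_l(\tau,y)=r_l(f(\tau,y))$,
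$l=1,\ldots,k$, extend holomorphically to $\D_\delta\times V$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $i$ and $v$. The set
\[
   B'=\{(t,y)\in\C\times U_0\colon t=0\ \text{ or }\ (e_i+tv,y)\in B\}
\]
is a proper algebraic subset. Its components other than $\{0\}\times U_0$
meet $\{0\}\times U_0$ in a proper closed subset. We obtain $U_1$ by deleting
these subsets from $U_0$, for the finitely many pairs $(i,v)$. If
$y_0\in U_1$, then $B'$ coincides with $\{t=0\}$ on some product
$\D_{\delta_0}\times V$, where $V$ is a ball around $y_0$.

Pull the covering $M_0$ back to $(\C\times U_0)\setminus B'$, and let $P$ be
the normalization of $\C\times U_0$ in this finite \'etale cover. Over
$\D_{\delta_0}\times V$ the space $P$ is a normal finite cover, unramified
outside $\{t=0\}$. It is therefore a disjoint union of products
$\D_\delta\times V$, each mapped by $t=\tau^q$. These give the maps $f$ and
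property (a).

By (L1), the pullback of $\eta_l$ to the \'etale cover is logarithmic. By
(L2), it has at most a logarithmic pole along $\{\tau=0\}$. Its coefficients
that do not involve $d\tau$ are thus holomorphic on $\D_\delta\times V$.
Since $\eta_l\equiv\iota_{r_l}\Omega$ modulo $d\tau$, this proves (b).
\end{proof}

Fix $y_0\in U_1$. We call the maps in Lemma \ref{lem:branches}
{\em branches}. By \eqref{eq:dA}, the velocity $A$ along a branch converges
as $\tau\to0$ to the vector field $\xi(y)=r_i(0,y)$. Also by \eqref{eq:dA},
its derivative with respect to $t=\tau^q$ is $\sum_lv_lr_l$, which is
bounded. Hence
\begin{equation}
\label{eq:Lipschitz}
   A(f(\tau,y_0))=\xi(y_0)+O(|t|).
\end{equation}
We call $\xi(y_0)$ a {\em limit velocity}. The next two lemmas complete the
proof.

\begin{lemma}
\label{lem:discs}
For each branch there are a neighborhood $V'$ of $y_0$, a number
$\epsilon>0$, and holomorphic maps $h_\nu\colon V'\times\D_\nu\to U$
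$(\nu=1,2,\ldots)$ with $h_\nu(y,0)=y$, which converge on
$V'\times\D_\epsilon$ to a map $h$ with $\di_wh(y_0,0)=\xi(y_0)$. If
$\varphi$ is a regular function on $U$, then $\varphi(h(y_0,w))$ is a Laurent
polynomial in $e^w$.
\end{lemma}

\begin{proof}
Write $u=e_i+\tau^qv$ and $G_\tau(s,y)=f(\tau,y)(s)$ for $\tau\ne0$. By Lemma
\ref{lem:branches}(b), the vector field $R=R_\tau(s,y)$ in
\eqref{eq:transport} is holomorphic in $(\tau,s,y)$ near $(0,0,y_0)$. For
$(\tau,s,y)$ in a smaller neighborhood of this point, let $\gamma$ solve
\[
   \gamma'(\sigma)=-R_\tau(\sigma,\gamma(\sigma)),\qquad \gamma(s)=y .
\]
The value $\gamma(0)$ is holomorphic in $(\tau,s,y)$. If $\tau\ne0$, then
$G_\tau(\sigma,\gamma(\sigma))$ is independent of $\sigma$ by
\eqref{eq:transport}, and so $G_\tau(s,y)=\gamma(0)$. Thus $G_\tau(s,y)$
extends holomorphically to a neighborhood of $(0,0,y_0)$, and
$\di_sG_0(0,y)=\xi(y)$.

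Substitute $s=1-e^{-w}$. As $\tau\to0$, the function $1-su_l$ tends to
$e^{-w}$ if $l=i$ and to $1$ if $l\ne i$, locally uniformly in $w\in\C$. So
we can choose nonzero $\tau_\nu\to0$ such that none of these functions
vanishes on $\D_\nu$ for $\tau=\tau_\nu$. The maps
\[
   h_\nu(y,w)=G_{\tau_\nu}(1-e^{-w},y)
\]
then send $V\times\D_\nu$ into $U$. On a fixed neighborhood of $(y_0,0)$ they
converge uniformly to $h(y,w)=G_0(1-e^{-w},y)$, which has the stated
velocity.

Suppose that $\varphi$ has poles of order at most $\mu$ along $D$. By
transversality,
\[
   \varphi(G_\tau(s,y_0))\prod_{l=1}^k(1-su_l)^\mu
\]
is a polynomial in $s$ of degree at most $k\mu$ for $\tau\ne0$. These
polynomials converge near $s=0$ as $\tau\to0$. Therefore
$\varphi(G_0(s,y_0))(1-s)^\mu$ is a polynomial, which gives the last
assertion.
\end{proof}

\begin{lemma}
\label{lem:span}
The limit velocities of all branches, taken over all $i$ and all $v\in\cV$,
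span $T_{y_0}U$.
\end{lemma}

\begin{proof}
Let $\alpha=\sum_j\alpha_j\,dz_j$, with $\alpha_j\in\C$, annihilate all limit
velocities at $y_0$. For $(u,y)\notin B$ write
\[
   \prod_{f\in\Phi^{-1}(u,y)}\bigl(T-\alpha(A(f))\bigr)
   =T^N+\sum_{l=1}^Nc_l(u,y)\,T^{N-l}.
\]
The coefficients $c_l$ are rational functions on $\C^k\times U_0$. By Lemma
\ref{lem:integral} they are integral over the normal ring $\C[U_0][u]$, so
they belong to it. By (M1), $c_l$ is homogeneous of degree $l$ in $u$. Set
$p_l(u)=c_l(u,y_0)$.

Fix $i$ and $v\in\cV$. By Lemma \ref{lem:branches}(a) and
\eqref{eq:Lipschitz}, all $N$ numbers $\alpha(A(f))$ with
$\Phi(f)=(e_i+tv,y_0)$ are $O(|t|)$ as $t\to0$. Hence
$p_l(e_i+tv)=O(|t|^l)$. On the other hand, homogeneity gives
\[
   p_l(e_i+tv)=t^lp_l(v)+t^{l-1}\frac{\di p_l}{\di u_i}(v)
   +\text{terms of lower degree in $t$}.
\]
So $\di p_l/\di u_i$ vanishes on $\cV$, and by the choice of $\cV$ it
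vanishes identically. This holds for every $i$. Since $p_l$ is homogeneous of
positive degree, $p_l=0$.

It follows that $\alpha(A(f))=0$ for all $f$ in $M_0\cap x^{-1}(y_0)$, which
is a nonempty open subset of the fiber $x^{-1}(y_0)$. By (M2), the image of
this set under $A$ is open in $T_{y_0}U$. Thus $\alpha=0$.
\end{proof}

Choose $n$ branches whose limit velocities form a basis of $T_{y_0}U$, and
apply Lemma \ref{lem:discs} to each of them. This proves both parts of
Proposition \ref{prop:key} at every point $y_0\in U_1$. \qed

\section{Proof of Theorems \ref{th:affine} and \ref{th:measure}}
\label{sec:affine}

We need the following result of Xu \cite{Xu}.

\begin{theorem}[Xu]
\label{th:Xu}
The smooth locus of a Fano variety with Kawamata log terminal {\rm (klt)}
singularities is rationally connected; that is, it contains a very free
rational curve.
\end{theorem}

The same conclusion holds for a projective variety $S$ of {\em Fano type},
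meaning that $(S,\Gamma)$ is klt and $-(K_S+\Gamma)$ is ample for some
effective $\Q$-divisor $\Gamma$. Indeed, by \cite{BCHM} the anticanonical
model $S'$ of $S$ exists, and $S\dashrightarrow S'$ is a birational
contraction. Choose a klt boundary on $S$ which is $\Q$-linearly equivalent
to $-K_S$. Its pushforward is again klt, so $S'$ is a klt Fano variety.
Outside a subset of codimension two, $S'$ is isomorphic to an open subset of
$S_{\rm reg}$, and a general very free curve in $S'_{\rm reg}$ avoids that
subset.

Let $Y$ be a smooth affine variety of dimension $n\ge1$ which is not of
logarithmic general type. Resolve a projective closure of $Y$ by blow-ups
with centers at infinity. This gives a smooth compactification $X$ whose
boundary $D$ has simple normal crossings and is the support of an effective
ample divisor $H$. For a small rational $\epsilon>0$ and a general effective
$\Q$-divisor $H'\sim_\Q H$, the divisor
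\[
   \Theta=D-\epsilon H+\epsilon H'\sim_\Q D
\]
is effective and big, and $(X,\Theta)$ is klt. By \cite{BCHM}, a minimal
model program for $K_X+\Theta$ ends with a birational contraction
$\psi\colon X\dashrightarrow X'$ to a $\Q$-factorial projective variety.
Writing $\Theta'=\psi_*\Theta$, there is a morphism $p\colon X'\to Z$ with
connected fibers such that one of the following holds:
\begin{itemize}
\item[(1)] $K_{X'}+\Theta'$ is $\Q$-linearly equivalent to the pullback of an
ample $\Q$-divisor on $Z$, and $\dim Z=\bar\kappa(Y)$;
\item[(2)] $\bar\kappa(Y)=-\infty$, $\dim Z<n$, and $-(K_{X'}+\Theta')$ is
$p$-ample.
\end{itemize}
In both cases a general fiber $S$ of $p$ has positive dimension. Since
$K_X+D\sim_\Q K_X+\Theta$, the steps of the program are also
$(K_X+D)$-negative. Hence $(X',D')$ is log canonical, where $D'=\psi_*D$.

The pair $(S,\Theta'|_S)$ is klt, $-(K_S+\Theta'|_S)$ is nef, and
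$\Theta'|_S$ is big. Write $\Theta'|_S$, up to $\Q$-linear equivalence, as
the sum of an ample divisor and an effective divisor $E$. For small rational
$\delta>0$, the boundary $(1-\delta)\Theta'|_S+\delta E$ shows that $S$ is of
Fano type. So $S_{\rm reg}$ contains a very free rational curve.

The pair $(S,D'|_S)$ is log canonical, $D'|_S$ is reduced, and
$-(K_S+D'|_S)$ is semiample. As in the proof of Corollary
\ref{cor:complements}, there is a Calabi--Yau pair $(S,\Delta)$ with
$\lfloor\Delta\rfloor=D'|_S$.

Since $\psi$ is a birational contraction, there is a closed subset
$\Sigma\subset X'$ of codimension at least two such that $\psi^{-1}$ embeds
$X'\setminus\Sigma$ as an open subset of $X$. For general $S$, the set
$\Sigma\cap S$ has codimension at least two in $S$ and contains
$S_{\rm sing}$. Thus
\[
   S^\circ=S\setminus(D'\cup\Sigma)
\]
is a manifold of the kind considered in Theorem \ref{th:main}, and
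$\psi^{-1}$ embeds it in $Y$.

\begin{proof}[Proof of Theorem \ref{th:affine}]
If $\bar\kappa(Y)=0$, then we are in case (1) and $Z$ is a point. So
$S^\circ$ is a Zariski open subset of $Y$. By \eqref{eq:generic}, $Y$ has LAP
on a nonempty Zariski open subset. By Theorem \ref{th:LAP}, $Y$ is Oka.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:measure}]
Assume (a). Apply \eqref{eq:Cstar} to the embedding $S^\circ\to Y$. It shows
that a general point of each general $S^\circ$ lies on the image of a
nonconstant morphism $\C^*\to Y$. Such morphisms are given by Laurent
polynomials, so they are parametrized by countably many varieties $T$.

If none of the maps $T\times\C^*\to Y$ were dominant, all these curves would
lie in a countable union of proper subvarieties of $Y$. A very general
$S^\circ$ is contained in none of these subvarieties, and so they cannot
cover a nonempty Zariski open subset of $S^\circ$. This contradiction proves
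(b).

Assume (b). At a general point the map $T\times\C^*\to Y$ is a submersion
with nonzero derivative along $\C^*$. Restrict it to a suitable
$(n-1)$-dimensional polydisc in $T$ and compose with the exponential map of
$\C^*$. We obtain a holomorphic map $\D_1^{n-1}\times\C\to Y$ of generic rank
$n$. The Kobayashi--Eisenman measure vanishes on the source, and hence on a
nonempty open subset of $Y$. This is (c).

Finally, (c) implies (a) because manifolds of logarithmic general type are
measure hyperbolic \cite{CG,Sakai}.
\end{proof}

\end{document}
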